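\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\gtwo}{\ensuremath{\textup{G}_2}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
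\newcommand{\vol}{\operatorname{vol}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\abs}[1]{\lvert#1\rvert}

\begin{document}

\title[Steady Laplacian solitons with compact quotients]{Steady Laplacian solitons with compact quotients:\\ the classification of extremally Ricci-pinched \gtwo-structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact $7$-manifold carries no nontrivial steady soliton of Bryant's Laplacian flow, but its universal cover can. The steady solitons of constant scalar curvature that arise in this way are the extremally Ricci-pinched (ERP) closed \gtwo-structures, which form the equality case of an integral inequality of Bryant. We classify them, with no symmetry assumption.

We show that every complete simply connected ERP structure with constant scalar curvature is invariant under a free action of $\R^4$ and comes from a complete maximal spacelike submanifold of the pseudo-hyperbolic space $\HH^{3,2}$. Every compact ERP manifold is finitely covered by a flat coassociative $4$-torus bundle over a closed $3$-manifold, and we characterise the subgroups of $\SL(4,\Z)$ that occur as its monodromy. Using integral representations of a Coxeter group we then construct infinitely many compact ERP manifolds that fibre over hyperbolic $3$-manifolds. They appear to be the first compact examples that are not locally homogeneous.
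\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Laplacian flow and its solitons}
Bryant's Laplacian flow \cite{Bryant} deforms a closed \gtwo-structure $\varphi$ on a $7$-manifold by $\partial_t\varphi=\Delta_\varphi\varphi$. Its stationary points are the torsion-free \gtwo-structures. Its self-similar solutions come from \emph{Laplacian solitons}, that is, solutions of
\begin{equation}\label{eq:soliton}
d\varphi=0,\qquad \Delta_\varphi\varphi=\lambda\varphi+\mathcal{L}_X\varphi
\end{equation}
for a vector field $X$ and a constant $\lambda$. The soliton is \emph{steady} if $\lambda=0$.

The system \eqref{eq:soliton} is overdetermined, and global solutions are hard to find. Haskins and Nordstr\"om \cite{HN} imposed a cohomogeneity-one symmetry, classified the complete $\textup{SU}(3)$-invariant steady solitons, and found that they behave quite unlike steady Ricci solitons. Shrinkers and expanders with symmetry are studied in \cite{HN,HJN}. All these examples are noncompact. Indeed, on a compact manifold there are no shrinkers and every steady soliton is torsion-free \cite{Lin}.

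This does not mean that steady solitons are irrelevant to the flow on compact manifolds. The form $\varphi$ may descend to a compact quotient although $X$ does not. The flow on the quotient is then eternal and its local geometry never changes, while the manifold is stretched in some directions. This paper determines all such solutions with constant scalar curvature.

\subsection{Extremally Ricci-pinched structures}
Let $\tau$ be the torsion $2$-form of a closed \gtwo-structure, so that $\Scal=-\frac12\abs{\tau}^2$. Bryant \cite[\S4.6]{Bryant} proved that on a compact manifold
\begin{equation}\label{eq:Bryant}
\int_M\abs{\Ric^0}^2\ \ge\ \frac{4}{21}\int_M\Scal^2,
\end{equation}
where $\Ric^0$ is the trace-free Ricci tensor. Equality holds if and only if
\begin{equation}\label{eq:ERP}
d\tau=\tfrac16\abs{\tau}^2\varphi+\tfrac16\ast(\tau\wedge\tau),
\end{equation}
and in that case $\abs{\tau}$ is constant. On any manifold, we call $\varphi$ \emph{extremally Ricci-pinched} (ERP) if it satisfies \eqref{eq:ERP} and $\abs{\tau}$ is a nonzero constant. We always scale so that $\abs{\tau}^2=6$.

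Bryant gave a homogeneous example, and the problem of finding all the compact ones goes back to his paper. Fino and Raffero \cite{FR} showed that the Laplacian flow of an ERP structure is eternal. Lauret and Nicolini \cite{LN} classified the left-invariant examples, all of which are steady solitons. Compact examples were constructed by Kath and Lauret \cite{KL} and by Ball \cite{Ball}; see \cite{Kennon} for recent work on the compact case. To our knowledge, all previously known compact examples are locally homogeneous.

The work closest to ours is Ball's local theory \cite{Ball}. He found a class of ERP structures corresponding to maximal spacelike submanifolds of a quadric in $\R^{3,3}$, obtained from it a complete inhomogeneous example, and classified the homogeneous examples. He also found infinitely many local solutions that do not belong to this class.

\subsection{Main results of the paper}
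Let $\R^{3,3}$ denote $\Lambda^2(\R^4)^*$, with the inner product defined by $\alpha\wedge\beta=2\langle\alpha,\beta\rangle\,dx^{1234}$. The group $\SL(4,\R)$ acts on it by isometries. Put
\[
\HH^{3,2}=\{u\in\R^{3,3}:\langle u,u\rangle=-3\}.
\]
A \emph{maximal submanifold} will mean a connected spacelike $3$-dimensional submanifold $B\subset\HH^{3,2}$ with vanishing mean curvature. The inclusion $u\colon B\to\Lambda^2(\R^4)^*$ can be viewed as a $2$-form on $B\times\R^4$. For a suitable orientation of $B$, the form
\begin{equation}\label{eq:phiB}
\varphi_B=\vol_B+du
\end{equation}
is an ERP structure and a steady soliton (Proposition~\ref{prop:semiflat}). These are the examples of Ball's class. Our first result says that completeness excludes all other local solutions.

\begin{mtheorem}[Complete ERP structures]\label{mthm:complete}
Every complete simply connected ERP manifold is isomorphic to $(B\times\R^4,\varphi_B)$ for a complete maximal submanifold $B\subset\HH^{3,2}$, which is unique up to the action of $\SL(4,\R)$. In particular, it is diffeomorphic to $\R^7$ and is a steady Laplacian soliton. Its automorphism group is $G_B\ltimes\R^4$, where $G_B\subset\SL(4,\R)$ is the stabiliser of $B$.
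\end{mtheorem}

The complete maximal submanifolds are known. An orthogonal splitting $\R^{3,3}=\R^{3,0}\oplus\R^{0,3}$ identifies the space of null rays with $\Sph^2\times\Sph^2$. An \emph{admissible sphere} is the graph of a $1$-Lipschitz map $f\colon\Sph^2\to\Sph^2$ with $f(-x)\ne-f(x)$ for all $x$.

\begin{theorem}[Seppi--Smith--Toulisse \cite{SST}]\label{thm:SST}
Taking the asymptotic boundary is a bijection from the set of complete maximal submanifolds of $\HH^{3,2}$ to the set of admissible spheres.
\end{theorem}

So the complete simply connected ERP manifolds are parametrised by admissible spheres modulo $\SL(4,\R)$. We turn to compact manifolds.

\begin{mtheorem}[Compact ERP manifolds]\label{mthm:compact}
Let $\varphi$ be a closed \gtwo-structure on a compact connected manifold $M$, and suppose that $\varphi$ is not torsion-free. The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
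\item Equality holds in Bryant's inequality \eqref{eq:Bryant}.
\item The universal cover of $(M,\varphi)$ is a steady Laplacian soliton with constant scalar curvature.
\item Up to scale, $(M,\varphi)=(B\times\R^4,\varphi_B)/\Gamma$, where $B$ is a complete maximal submanifold, $\Gamma\subset G_B\ltimes\R^4$ acts freely, $\Lambda=\Gamma\cap\R^4$ is a lattice in $\R^4$, and the linear part $\Gamma_0\subset\SL(\Lambda)$ of $\Gamma$ acts properly and cocompactly on $B$.
\end{enumerate}
Such an $M$ is aspherical, and is finitely covered by a flat bundle of coassociative $4$-tori over a closed $3$-manifold. A torsion-free subgroup of $\SL(4,\Z)$ occurs as $\Gamma_0$ if and only if it has cohomological dimension $3$ and preserves an admissible sphere.
\end{mtheorem}

The last sentence turns the existence of compact examples into a question about discrete groups. It has a positive answer far from the homogeneous examples.

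\begin{mtheorem}[Inhomogeneous compact examples]\label{mthm:examples}
There are compact ERP manifolds that are flat $\T^4$-bundles over closed hyperbolic $3$-manifolds and have Zariski-dense monodromy in $\SL(4,\Z)$. The identity component of the automorphism group of the universal cover is $\R^4$, so these \gtwo-structures are not locally homogeneous. Infinitely many pairwise non-isomorphic steady solitons occur as their universal covers.
\end{mtheorem}

By contrast, Bryant's original example, for which $B$ is a totally geodesic hyperbolic space, has no compact quotient (Corollary~\ref{cor:Bryant}).

\begin{remark}
We do not treat steady solitons whose scalar curvature is not constant. Nor do we settle whether a compact manifold can carry an expanding soliton.
\end{remark}

\subsection{Organisation of the paper}
Section~\ref{s:ERP} proves that (ii) implies (i) in Theorem~\ref{mthm:compact}, and recalls that an ERP manifold has complementary associative and coassociative foliations. Section~\ref{s:semiflat} describes the solitons \eqref{eq:phiB}.

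Theorem~\ref{mthm:complete} is proved in Section~\ref{s:complete} by applying three vanishing arguments to the coassociative leaves. The first, due to Fine and Yao, shows that the leaves are hyperK\"ahler. The second is a noncompact version of Sekigawa's argument for almost K\"ahler Einstein metrics, and shows that they are flat. The third shows that their affine structure does not change from leaf to leaf.

In Section~\ref{s:compact} we show that on a compact manifold the leaves close up. This combines the structure theory of lattices with the harmonicity of the Gauss map of $B$. Section~\ref{s:examples} constructs the examples of Theorem~\ref{mthm:examples}, and Section~\ref{s:Ricci} compares the results with Ricci flow.

\section{Closed \gtwo-structures and the ERP condition}\label{s:ERP}

We follow the conventions of \cite{Bryant}. In an adapted coframe,
\[
\varphi=e^{123}+\sum_i e^i\wedge\theta_i,\qquad
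\ast\varphi=e^{4567}+e^{23}\wedge\theta_1+e^{31}\wedge\theta_2+e^{12}\wedge\theta_3,
\]
where $\theta_1=e^{45}+e^{67}$, $\theta_2=e^{46}-e^{57}$ and $\theta_3=-e^{47}-e^{56}$. If $\varphi$ is closed, its torsion is the unique $\tau\in\Omega^2_{14}$ with $d{\ast\varphi}=\tau\wedge\varphi$, and $\Delta_\varphi\varphi=d\tau$. We write $\Delta$, without the subscript $\varphi$, for the operator $\operatorname{div}\operatorname{grad}$ on functions.

\subsection{Steady solitons with compact quotients}
The torsion satisfies the pointwise identities
\[
\langle d\tau,\varphi\rangle=\abs{\tau}^2,\qquad
\langle\ast(\tau\wedge\tau),\varphi\rangle=-\abs{\tau}^2,\qquad
\abs{\tau\wedge\tau}^2=\abs{\tau}^4.
\]
On a compact manifold $\int d\tau\wedge\tau\wedge\tau=0$. Therefore
\begin{equation}\label{eq:square}
\int_M\bigl|d\tau-\tfrac16\abs{\tau}^2\varphi-\tfrac16\ast(\tau\wedge\tau)\bigr|^2
=\int_M\bigl(\abs{d\tau}^2-\tfrac16\abs{\tau}^4\bigr).
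\end{equation}
Along Laplacian flow $\partial_t\vol=\frac13\abs{\tau}^2\vol$, and by \cite[\S6]{Bryant} the total volume $V$ satisfies
\begin{equation}\label{eq:V''}
V''=\int_M\bigl(\tfrac29\abs{\tau}^4-\tfrac23\abs{d\tau}^2\bigr).
\end{equation}

\begin{prop}\label{prop:steady}
Suppose that $M$ is compact and that the universal cover of $(M,\varphi)$ is a steady soliton with constant scalar curvature. Then \eqref{eq:ERP} holds.
\end{prop}

\begin{proof}
Consider the Laplacian flow on $M$ starting at $\varphi$. At $t=0$, the function $\partial_t\abs{\tau}^2$ is the linearisation of $\varphi\mapsto\abs{\tau}^2$ in the direction $d\tau$. This is a local, diffeomorphism-invariant expression. On the universal cover $d\tau=\mathcal{L}_X\varphi$, so $\partial_t\abs{\tau}^2=X\abs{\tau}^2=0$. Differentiating $V'=\frac13\int\abs{\tau}^2$ gives $V''(0)=\frac19\int\abs{\tau}^4$. By \eqref{eq:V''}, the right-hand side of \eqref{eq:square} vanishes.
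\end{proof}

\subsection{The two foliations}\label{ss:foliations}
Let $\varphi$ be ERP. Bryant \cite[\S4.6]{Bryant} shows by a local computation that \eqref{eq:ERP} makes $d\abs{\tau}^2$ a nonzero constant multiple of $\ast\tau^3$. Hence $\tau^3=0$. Since $\abs{\tau}^2=6$, at each point there is an adapted coframe in which
\[
\tau=\sqrt3\,(e^{45}-e^{67}).
\]
The forms $\mu=e^{4567}=-\frac16\tau\wedge\tau$ and $\chi=e^{123}=\ast\mu$ are globally defined, and \eqref{eq:ERP} reads
\begin{equation}\label{eq:dtau}
d\tau=\varphi-\chi=\sum_i e^i\wedge\theta_i .
\end{equation}
So $\chi$ is closed. The form $\mu$ is also closed, because $\tau\wedge\theta_i=0$. Consequently $\cP=\ker\mu$ and $\cQ=\ker\chi$ are orthogonal integrable distributions, of ranks $3$ and $4$. The leaves of $\cP$ are associative and those of $\cQ$ are coassociative. The Ricci tensor is $-g$ on $\cP$ and vanishes on $\cQ$. All of this is due to Bryant.

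Choose local product coordinates $(y,x)\in\R^3\times\R^4$ for the two foliations. Being closed, $\mu$ depends only on $x$ and $\chi$ only on $y$, so we can take $\chi=dy^{123}$. We regard $\tau$ as a $2$-form in the variables $x$, depending on the parameter $y$. Write $d_x$ for the exterior derivative in $x$, and $\partial_i=\partial/\partial y^i$. Then \eqref{eq:dtau} says that
\begin{equation}\label{eq:local}
d_x\tau=0,\qquad \varphi=dy^{123}+\sum_i dy^i\wedge\omega_i,\qquad\text{where }\omega_i=\partial_i\tau .
\end{equation}
On each leaf of $\cQ$ the forms $\omega_i$ are closed and span the self-dual forms, while $\tau$ is closed, anti-self-dual and of constant length. The metric on $\cP$ is $h_{ij}\,dy^idy^j$, where
\begin{equation}\label{eq:h}
\omega_i\wedge\omega_j=2h_{ij}\,\mu,\qquad\det h=1 .
\end{equation}
We have $\ast\varphi=\mu+\sum h^{ij}(\partial_j\lrcorner\chi)\wedge\omega_i$ and $\tau\wedge\varphi=\tau\wedge\chi$. So the equation $d{\ast\varphi}=\tau\wedge\varphi$ splits into the two equations
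\begin{equation}\label{eq:coclosed}
d_x\Bigl(\sum_i h^{ij}\omega_i\Bigr)=0,\qquad \sum_{i,j}\partial_j(h^{ij}\partial_i\tau)=\tau .
\end{equation}

\section{Semi-flat steady solitons}\label{s:semiflat}

The construction in this section is due to Ball \cite{Ball}. It is modelled on Baraglia's description of semi-flat torsion-free \gtwo-structures \cite{Baraglia}.

\begin{lemma}\label{lem:graph}
A spacelike immersion of a connected $3$-manifold $B$ in $\R^{3,3}$ with complete induced metric is an embedding onto an entire graph over $\R^{3,0}$.
\end{lemma}

\begin{proof}
The projection $B\to\R^{3,0}$ is a local diffeomorphism that does not decrease lengths. As $B$ is complete, it is a covering map, and hence a diffeomorphism.
\end{proof}

A positive $3$-plane in $\R^{3,3}$ is the space of self-dual forms of a unique inner product on $\R^4$ with volume form $\mu=dx^{1234}$. It is oriented by any basis of the form $(\theta_1,\theta_2,\theta_3)$. A spacelike submanifold $B$ is therefore oriented, and it has a \emph{Gauss map} $G$ with values in the inner products on $\R^4$ of determinant $1$. A spacelike $B\subset\HH^{3,2}$ is maximal if and only if its position vector satisfies $\Delta u=u$.

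\begin{prop}\label{prop:semiflat}
Let $B\subset\HH^{3,2}$ be a maximal submanifold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\varphi_B$ is an ERP structure, with torsion $\tau=u$ and metric $g_B+G_{ab}\,dx^adx^b$. It is complete if $B$ is complete.
\item $\varphi_B$ is a steady soliton, with $X=\frac12\sum x^a\partial/\partial x^a$. Its Laplacian flow is $\vol_B+e^t\,du$.
\item The Gauss map is harmonic: $\Delta G=\sum_i(\nabla_iG)\,G^{-1}(\nabla_iG)$ in an orthonormal frame of $B$.
\end{enumerate}
\end{prop}

\begin{proof}
In an oriented orthonormal coframe of $B$ we have $du=\sum e^i\wedge\theta_i$, where the $\theta_i$ are the standard self-dual forms of $G$. So $\varphi_B$ is a closed \gtwo-structure with the stated metric, and $\ast\varphi_B=\mu+\ast_Bdu$. Since $\langle u,du\rangle=0$, the form $u$ is anti-self-dual, and so is of type $14$. Moreover
\[
d{\ast\varphi_B}=\Delta u\wedge\vol_B=u\wedge\varphi_B .
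\]
Thus $\tau=u$, $\abs{\tau}^2=6$ and $\ast(\tau\wedge\tau)=-6\vol_B$, which gives \eqref{eq:ERP}. If $B$ is complete, a path of finite length stays over a compact subset of $B$, where the metric is uniformly equivalent to a product. This proves (i).

For (ii), note that $\mathcal{L}_X\varphi_B=du=d\tau$.

For (iii), since $\det G=1$, the Ricci tensor of $g_B+G_{ab}\,dx^adx^b$ in the directions of $\R^4$ is $-\frac12\bigl(\Delta G-\sum(\nabla_iG)G^{-1}(\nabla_iG)\bigr)$. These directions span $\cQ$, on which the Ricci tensor vanishes.
\end{proof}

\section{Complete ERP structures}\label{s:complete}

Throughout this section $(M,\varphi)$ is a complete ERP manifold. The leaves of $\cQ$ are then complete in their induced metrics.

\subsection{The leaves are hyperK\"ahler}
The next lemma is an application of the theorem of Fine and Yao that a complete torsion-free hypersymplectic structure is hyperK\"ahler \cite{FY2}. We include the short argument.

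\begin{lemma}\label{lem:hk}
In every product chart, $h$ depends only on $y$. On each leaf of $\cQ$ the forms $\omega_i$ are parallel, and the leaf is hyperK\"ahler.
\end{lemma}

\begin{proof}
Under a change of chart, the triple $(\omega_i)$ on a given leaf changes by a constant matrix in $\SL(3,\R)$. So $\omega_i$ and $h$ are globally defined on the universal cover $Y$ of the leaf.

Consider $dy^{123}+\sum dy^i\wedge\omega_i$ on $\R^3\times Y$, where the $\omega_i$ are now taken to be independent of $y$. This \gtwo-structure is closed, and it is coclosed by the first equation of \eqref{eq:coclosed}. Its metric $h_{ij}dy^idy^j+g_Y$ is therefore Ricci-flat. By the formulae for the Ricci tensor of such a metric \cite[\S3]{FY1}, this means that the map $h\colon Y\to\SL(3,\R)/\SO(3)$ is harmonic and that
\[
\Ric_Y=\tfrac14 S,\qquad S(v,w)=\operatorname{tr}(h^{-1}\partial_vh\;h^{-1}\partial_wh).
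\]
In particular $\Ric_Y\ge0$. The target of $h$ has nonpositive curvature, so the Bochner formula gives
\[
\tfrac12\Delta\abs{dh}^2\ge\tfrac14\abs{S}^2\ge\tfrac1{16}\abs{dh}^4 .
\]
On a complete manifold with Ricci curvature bounded below, a nonnegative function with $\Delta f\ge cf^2$ and $c>0$ vanishes identically \cite{CY}. So $h$ is constant on $Y$. After a constant linear change, the $\omega_i$ are then a closed orthonormal triple of self-dual forms, which is a hyperK\"ahler triple.
\end{proof}

\subsection{The leaves are flat}
With its orientation reversed, a leaf is a Ricci-flat almost K\"ahler manifold with symplectic form $\tau/\sqrt3$. Sekigawa \cite{Sekigawa} proved by a Chern--Weil argument that a compact almost K\"ahler Einstein manifold with nonnegative scalar curvature is K\"ahler. The local statement is false. The next lemma uses Sekigawa's idea. It works for complete metrics because in dimension $4$ the relevant integral is scale-invariant.

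\begin{lemma}\label{lem:goldberg}
Let $Y$ be a complete oriented Ricci-flat $4$-manifold, and let $\eta_1$ be a closed self-dual form with $\abs{\eta_1}^2=2$. Then $\eta_1$ is parallel and the bundle $\Lambda^2_+Y$ is flat.
\end{lemma}

\begin{proof}
Locally choose an orthonormal coframe $e^0,\dots,e^3$ with
\[
\eta_1=e^{01}+e^{23},\qquad\eta_2=e^{02}+e^{31},\qquad\eta_3=e^{03}+e^{12}.
\]
For $(ijk)$ a cyclic permutation of $(123)$, write
\[
\nabla\eta_i=a_k\otimes\eta_j-a_j\otimes\eta_k,\qquad F_i=da_i+a_j\wedge a_k .
\]
The $F_i$ are the components of the curvature of $\Lambda^2_+Y$. Since $Y$ is Ricci-flat, $F_i=\sum_j m_{ij}\eta_j$ for a symmetric trace-free matrix $(m_{ij})$.

The equation $d\eta_1=0$ says that $a_3\wedge\eta_2=a_2\wedge\eta_3$. At a given point we can rotate the coframe, keeping the $\eta_i$ fixed, so that $a_2=se^0$ with $s\ge0$. Then $a_3=-se^1$. It follows that
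\begin{equation}\label{eq:aa}
\begin{gathered}
a_2\wedge\eta_2+a_3\wedge\eta_3=0,\qquad a_2\wedge a_3\wedge\eta_1=-s^2\vol,\\
a_2\wedge a_3\wedge\eta_2=a_2\wedge a_3\wedge\eta_3=0 .
\end{gathered}
\end{equation}
Differentiating the first identity gives
\[
F_2\wedge\eta_2+F_3\wedge\eta_3+2a_2\wedge a_3\wedge\eta_1=0 .
\]
Hence $m_{22}+m_{33}=s^2$, and so $m_{11}=-s^2$.

The $3$-form $\beta=a_2\wedge F_2+a_3\wedge F_3$ is unchanged by rotations of $(\eta_2,\eta_3)$, so it is globally defined. The Bianchi identities
\[
dF_2=F_3\wedge a_1-a_3\wedge F_1,\qquad dF_3=F_1\wedge a_2-a_1\wedge F_2
\]
and \eqref{eq:aa} give
\[
d\beta=F_2\wedge F_2+F_3\wedge F_3+2a_2\wedge a_3\wedge F_1=\mathcal{E}\vol,\qquad
\mathcal{E}=\abs{F_2}^2+\abs{F_3}^2+2s^4 .
\]
Note that $\abs{\beta}\le C\mathcal{E}^{3/4}$.

Let $\zeta$ be a cut-off function that equals $1$ on a ball $B_R$, vanishes outside the concentric ball $B_{2R}$, and satisfies $\abs{d\zeta}\le2/R$. By the Bishop--Gromov inequality, $\int\abs{d\zeta}^4$ is bounded independently of $R$. Stokes' theorem and H\"older's inequality give
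\[
\int_Y\zeta^4\mathcal{E}\ \le\ C\int_Y\zeta^3\abs{d\zeta}\,\mathcal{E}^{3/4}\ \le\ C'\Bigl(\int_{Y\setminus B_R}\zeta^4\mathcal{E}\Bigr)^{3/4}.
\]
This shows first that $\int_Y\mathcal{E}<\infty$. Letting $R\to\infty$ then shows that $\mathcal{E}=0$. So $s=0$ and $F_2=F_3=0$. Finally $F_1=0$, because $(m_{ij})$ is symmetric and trace-free.
\end{proof}

\begin{corollary}\label{cor:flat}
The leaves of $\cQ$ are flat, and $\tau$ is parallel along each of them.
\end{corollary}

\begin{proof}
By Lemma~\ref{lem:hk} a leaf is Ricci-flat and its bundle $\Lambda^2_+$ is flat. Apply Lemma~\ref{lem:goldberg} to $\tau/\sqrt3$, with the orientation reversed. It shows that $\tau$ is parallel and that $\Lambda^2_-$ is flat as well.
\end{proof}

\subsection{The affine structure is the same on all leaves}
In a product chart, let $\nabla^y$ be the Levi-Civita connection of the leaf with parameter $y$. We view it as a flat connection in the variables $x$.

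\begin{lemma}\label{lem:affine}
The connection $\nabla^y$ does not depend on $y$.
\end{lemma}

\begin{proof}
Fix $x$, and give the space of $2$-forms at $x$ the inner product $\alpha\wedge\beta/2\mu$. By \eqref{eq:local} and \eqref{eq:h}, the map $y\mapsto\tau(y,x)$ is an isometric immersion for the metric $h$. By Lemma~\ref{lem:hk} this metric is the same for all $x$. The second fundamental form of the immersion is
\[
\II_{ij}=\partial_i\partial_j\tau-\sum_k\Gamma^k_{ij}(y)\,\partial_k\tau,
\]
where the $\Gamma^k_{ij}$ are the Christoffel symbols of $h$. Its trace is $\tau$, by the second equation of \eqref{eq:coclosed}.

Now fix $y$, and make a linear change of the coordinates $y^i$ so that $h_{ij}(y)=\delta_{ij}$. Each $\II_{ij}$ is a $2$-form on the leaf. It is closed, because $d_x\tau=0$ and the Christoffel symbols do not depend on $x$. It is anti-self-dual, because it is normal to the span of the $\omega_k$. So it is harmonic. The Gauss equation gives
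\[
\sum_{i,j}\langle\II_{ij},\II_{ij}\rangle=\langle\tau,\tau\rangle-\Scal(h)=-3-\Scal(h),
\]
and the right-hand side does not depend on $x$. Thus $\sum\abs{\II_{ij}}^2$ is constant along the leaf. As the leaf is flat,
\[
0=\Delta\sum\abs{\II_{ij}}^2=2\sum\abs{\nabla^y\II_{ij}}^2 .
\]
It follows that $\partial_j\omega_i=\II_{ij}+\sum\Gamma_{ij}^k\omega_k$ is parallel for $\nabla^y$.

Let $C_j=\partial_j\nabla^y$. This is a tensor, and $C_j(v)w=C_j(w)v$ because the connections are torsion-free. Differentiate the equation $\nabla^y\omega_i=0$ with respect to $y^j$. Since $\partial_j\omega_i$ is parallel, we find that each endomorphism $C_j(v)$ annihilates $\omega_1$, $\omega_2$ and $\omega_3$. So $C_j(v)$ lies in $\mathfrak{su}(2)$, and is skew-adjoint. A $3$-tensor that is symmetric in one pair of indices and skew in another vanishes. Hence $C_j=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:complete}]
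By Lemma~\ref{lem:affine} we can choose the coordinates $x^a$ in each product chart to be affine on all the leaves at once, with $\mu=dx^{1234}$. By Corollary~\ref{cor:flat},
\[
\tau=\sum_{a<b}u_{ab}(y)\,dx^a\wedge dx^b .
\]
Any two such systems of coordinates $x^a$ differ locally by an element of $\SL(4,\R)\ltimes\R^4$. As $M$ is simply connected, they continue to a global map $x\colon M\to\R^4$.

The corresponding sections $\partial/\partial x^a$ of $\cQ$ are commuting vector fields that preserve $\varphi$. They are complete, since each has constant length along each leaf. So they generate an action of $\R^4$, and $x(v\cdot p)=x(p)+v$. Therefore $M=B\times\R^4$, where $B=x^{-1}(0)$. The submanifold $B$ is connected and closed, and hence complete.

By \eqref{eq:h} and \eqref{eq:coclosed}, the map $u=(u_{ab})\colon B\to\HH^{3,2}$ is an isometric immersion with $\Delta u=u$. By Lemma~\ref{lem:graph} it is an embedding onto a complete maximal submanifold, and $B\cong\R^3$. Equation \eqref{eq:dtau} says that $\varphi=\varphi_B$. By Proposition~\ref{prop:semiflat} this is a steady soliton.

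An isomorphism $(B\times\R^4,\varphi_B)\to(B'\times\R^4,\varphi_{B'})$ preserves $\tau$, $\mu$, both foliations, and the affine structure of the leaves of $\cQ$. It therefore has the form $(b,x)\mapsto(f(b),Ax+c)$ with $A\in\SL(4,\R)$. It preserves $\tau$ exactly when $f$ is the restriction to $B$ of the action of $A$ on $\R^{3,3}$. Conversely, every map of this form is an isomorphism. This proves the uniqueness of $B$ and the description of the automorphism group.
\end{proof}

\section{Compact quotients}\label{s:compact}

Let $B$ be a complete maximal submanifold. The group $G_B\ltimes\R^4$ is a closed subgroup of the isometry group of $B\times\R^4$, so it acts properly. Likewise $G_B$ acts properly on $B$, and the stabiliser of a point $b$ is contained in the orthogonal group of $G(b)$.

Let $\Gamma\subset G_B\ltimes\R^4$ be a discrete subgroup with compact quotient $(B\times\R^4)/\Gamma$, and let $\Gamma_0\subset G_B$ be its linear part. Then $\Gamma_0$ acts cocompactly on $B$. At this stage we do not know that $\Gamma_0$ is discrete, since the leaves of $\cQ$ might not close up.

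\subsection{Invariant subspaces}

\begin{lemma}\label{lem:split}
Let $E\subset\R^4$ be a subspace on which $\Gamma_0$ acts with determinant $\pm1$. Then the orthogonal complement of $E$ with respect to $G(b)$ does not depend on $b\in B$.
\end{lemma}

\begin{proof}
Define $f=\log\det(G|_E)$, using a fixed basis of $E$. This function on $B$ is $\Gamma_0$-invariant, so it attains its maximum. At a given point $b$, choose a $G(b)$-orthonormal basis of $\R^4$ adapted to $E\oplus E^\perp$. This changes $f$ only by a constant. Write
\[
\nabla_iG=\begin{pmatrix}P_i&R_i\\R_i^{T}&S_i\end{pmatrix}.
\]
By Proposition~\ref{prop:semiflat}(iii), at $b$ we have
\[
\Delta f=\sum_i\operatorname{tr}(P_i^2+R_iR_i^T)-\sum_i\operatorname{tr}(P_i^2)=\sum_i\abs{R_i}^2 .
\]
So $f$ is subharmonic, and by the strong maximum principle it is constant. Hence $R_i=0$ at every point. The matrices $-R_i$ are the derivatives of the map $b\mapsto E^\perp$, so this map is constant.
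\end{proof}

\subsection{The leaves close up}
We use three standard facts, all of which can be found in \cite{Raghunathan}.
\begin{enumerate}[label=(\alph*)]
\item (Auslander; Theorem~8.24.) Let $R$ be a closed connected solvable normal subgroup of a Lie group $H$, and let $\Gamma\subset H$ be discrete. Then the closure of the image of $\Gamma$ in $H/R$ has solvable identity component.
\item (Mostow; Theorem~3.3.) A lattice in a connected solvable Lie group meets the nilradical in a cocompact lattice.
\item (Chapter~II.) A lattice in a simply connected nilpotent Lie group meets the centre in a lattice.
\end{enumerate}

\begin{prop}\label{prop:lattice}
The group $\Gamma\cap\R^4$ is a lattice in $\R^4$.
\end{prop}

\begin{proof}
Let $L$ be the closure of $\Gamma_0$ in $G_B$. By (a), its identity component $L^\circ$ is solvable. Since $G_B\ltimes\R^4$ acts properly, $\Gamma$ is cocompact in it, and so also in the closed subgroup $L\ltimes\R^4$. Hence $\Gamma$ meets the open subgroup $L^\circ\ltimes\R^4$ in a cocompact lattice. By (b) it meets the nilradical $N$ of $L^\circ\ltimes\R^4$ in a lattice.

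The nilradical contains $\R^4$, so $N=U\ltimes\R^4$ for a connected subgroup $U\subset L^\circ$. As $N$ is nilpotent, $U$ consists of unipotent matrices. In particular $N$ is simply connected. Since $U$ acts faithfully on $\R^4$, the centre of $N$ is the subspace $E\subset\R^4$ of vectors fixed by $U$. By (c), $\Gamma\cap E$ is a lattice in $E$.

The group $\Gamma$ normalises $N$. So $\Gamma_0$ preserves both $E$ and the lattice $\Gamma\cap E$, and therefore acts on $E$ with determinant $\pm1$. By Lemma~\ref{lem:split}, $E$ has the same orthogonal complement $E^\perp$ for all the inner products $G(b)$. The group $U\subset G_B$ preserves $E$ and permutes these inner products, so it preserves $E^\perp$. If $E^\perp$ were nonzero, the unipotent group $U$ would fix a nonzero vector in it, contradicting the definition of $E$. Hence $E=\R^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:compact}]
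Suppose that (i) holds. Then $\varphi$ is ERP, so by Theorem~\ref{mthm:complete} we have $M=(B\times\R^4)/\Gamma$. By Proposition~\ref{prop:lattice}, $\Lambda=\Gamma\cap\R^4$ is a lattice. The group $\Gamma_0$ preserves $\Lambda$, so it is discrete and acts properly on $B$. This gives (iii). Proposition~\ref{prop:semiflat} shows that (iii) implies (ii), and Proposition~\ref{prop:steady} shows that (ii) implies (i).

The universal cover of $M$ is $\R^7$, so $M$ is aspherical. The group $\SL(\Lambda)$ has a torsion-free subgroup of finite index. After passing to a finite cover we may therefore assume that $\Gamma_0$ is torsion-free, and so acts freely on $B$. Then $M\to B/\Gamma_0$ is a flat bundle with coassociative fibres $\R^4/\Lambda$.

Finally, let $\Gamma_0\subset\SL(4,\Z)$ be torsion-free. By Theorem~\ref{thm:SST}, it preserves an admissible sphere if and only if it preserves a complete maximal submanifold $B$. It then acts freely and properly on $B\cong\R^3$. The quotient is compact if and only if $\Gamma_0$ has cohomological dimension $3$, because a noncompact connected $3$-manifold has the homotopy type of a $2$-complex. In that case $\Gamma=\Gamma_0\ltimes\Z^4$ satisfies (iii).
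\end{proof}

\subsection{Bryant's example}
Identify $\R^4$ with $\C^2$, with the complex orientation reversed. The real $(1,1)$-forms then make up a subspace $\R^{3,1}\subset\R^{3,3}$. The K\"ahler forms of the Hermitian inner products of a fixed determinant form a totally geodesic submanifold $B_0\cong\HH^3$ of $\HH^{3,2}$. The structure $\varphi_{B_0}$ is Bryant's example on $(\SL(2,\C)\ltimes\C^2)/\textup{SU}(2)$. It has quotients of finite volume, coming from the Bianchi groups. It is sometimes listed among the compact examples, so we record the following.

\begin{corollary}\label{cor:Bryant}
Bryant's example has no compact quotient.
\end{corollary}

\begin{proof}
Suppose that it has one. After passing to a finite cover, $\Gamma_0$ lies in the identity component $\{A\in\textup{GL}(2,\C):\abs{\det A}=1\}$ of $G_{B_0}$. It preserves a lattice $\Lambda\subset\C^2$ and acts properly and cocompactly on $\HH^3$.

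Such a group is irreducible on $\C^2$, and preserves no point or plane of $\HH^3$. Its real span is therefore the whole matrix algebra $M_2(\C)$. Its rational span $\mathcal{A}\subset\operatorname{End}(\Lambda\otimes\Q)$ thus satisfies $\mathcal{A}\otimes\R=M_2(\C)$. The centre of $\mathcal{A}$ is an imaginary quadratic field $K$, and $\Lambda\otimes\Q\cong K^2$. So a finite-index subgroup of $\Gamma_0$ is conjugate into $\textup{GL}(2,\mathcal{O}_K)$. But the quotient of $\HH^3$ by this group is not compact.
\end{proof}

\section{Compact examples over hyperbolic $3$-manifolds}\label{s:examples}

By Theorem~\ref{mthm:compact} we need a $3$-manifold group in $\SL(4,\Z)$ that preserves an admissible sphere. We first construct integral reflection groups of signature $(3,3)$. We then choose their parameters so that the invariant quadratic form is split over $\Q$, which allows us to lift them to $\SL(4,\Z)$.

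\subsection{A family of reflection groups}
For an integer $m\ge3$, let $V=\Z^6$ have basis $a,b,c,a',b',c'$ and symmetric bilinear form $q$ with matrix
\begin{equation}\label{eq:gram}
\begin{pmatrix}2I&-D\\-D^T&2I\end{pmatrix},\qquad
D=\begin{pmatrix}3&0&1\\1&3&0\\0&1&m\end{pmatrix}.
\end{equation}
For each basis vector $s$, the reflection $r_s(v)=v-q(v,s)s$ preserves $V$ and $q$.

Let $W$ be the Coxeter group on these six generators in which
\begin{itemize}
\item the pairs $(a,a')$, $(b,b')$ and $(c,c')$ have order $\infty$;
\item the pairs $(a',b)$, $(b',c)$ and $(c',a)$ have order $3$;
\item all other pairs commute.
\end{itemize}
The reflections $r_s$ define a representation $\rho_m\colon W\to\textup{O}(V,q)$.

The group $W$ does not depend on $m$. It is the reflection group of a \emph{Lambert cube}: a combinatorial cube with three pairwise disjoint edges, one in each direction, of dihedral angle $\pi/3$, and with all other angles right. By Andreev's theorem \cite{Andreev} this cube is realised as a compact polyhedron in $\HH^3$. So $W$ is a cocompact Kleinian group. In particular it is word hyperbolic, with boundary $\Sph^2$.

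\begin{lemma}\label{lem:splitform}
The form $q$ has signature $(3,3)$. For infinitely many $m$, including $m=6$, it is isometric over $\Q$ to the form $\langle\cdot,\cdot\rangle$ on $\Lambda^2(\Q^4)^*$.
\end{lemma}

\begin{proof}
Completing the square shows that $q$ is rationally equivalent to $2\bigl(I\oplus(-S)\bigr)$, where
\[
S=D^TD-4I=\begin{pmatrix}6&3&3\\3&6&m\\3&m&m^2-3\end{pmatrix},\qquad \det S=21m^2+18m-135 .
\]
The leading minors of $S$ are $6$, $27$ and $\det S>0$. So $S$ is positive definite, and is rationally equivalent to $\operatorname{diag}(6,2,3\det S)$.

The orthogonal basis $(1,1,-2)$, $(1,-1,0)$, $(1,1,1)$ shows that $I$ is rationally equivalent to $\operatorname{diag}(6,2,3)$. Hence if $\det S$ is a square, then $q$ is a sum of three hyperbolic planes over $\Q$. The same is true of $\langle\cdot,\cdot\rangle$.

For $n\ge0$ define integers $X$ and $Y$ by
\[
X+Y\sqrt{21}=(15+3\sqrt{21})(6049+1320\sqrt{21})^n .
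\]
The two factors have norms $36$ and $1$, so $X^2-21Y^2=36$. Also $X\equiv1\pmod7$. For $m=3(X-1)/7$ we find that
\[
\det S=\tfrac{27}{7}(X^2-36)=(9Y)^2 .
\]
The case $n=0$ gives $m=6$.
\end{proof}

From now on $m$ is one of these values, and we identify $V\otimes\Q$ isometrically with $\Lambda^2(\Q^4)^*$.

\begin{lemma}\label{lem:dense}
The Zariski closure of $\rho_m(W)$ has Lie algebra $\mathfrak{so}(3,3)$.
\end{lemma}

\begin{proof}
Identify $\mathfrak{so}(3,3)$ with $\Lambda^2(V\otimes\R)$, and let $\mathfrak{h}$ be the Lie algebra of the Zariski closure. It is invariant under $W$. The element $r_ar_{a'}$ has infinite order and acts trivially on the orthogonal complement of the plane spanned by $a$ and $a'$. So $a\wedge a'\in\mathfrak{h}$, and similarly $c\wedge c'\in\mathfrak{h}$. Now
\begin{align*}
r_b(a\wedge a')&=a\wedge a'+a\wedge b,& r_{b'}(a\wedge b)&=a\wedge b+3\,a\wedge b',\\
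r_c(a\wedge b')&=a\wedge b'+a\wedge c,& r_{c'}(a\wedge c)&=a\wedge c+m\,a\wedge c'-c\wedge c' .
\end{align*}
Hence $a\wedge v\in\mathfrak{h}$ for every $v$. As $q(a,a)\ne0$, these elements generate $\mathfrak{so}(3,3)$.
\end{proof}

\subsection{The invariant sphere}
We use the following result. It is due to Danciger--Gu\'eritaud--Kassel \cite{DGK} for right-angled groups and to Lee--Marquis \cite{LM} in general.

\begin{theorem}\label{thm:LM}
Let $W$ be an infinite irreducible word hyperbolic Coxeter group, with generators $s$ and orders $m_{st}$. Let $q$ be a nondegenerate symmetric form of signature $(k,l+1)$ with
\[
q(s,s)=2,\qquad q(s,t)=-2\cos(\pi/m_{st})\ \text{ if }m_{st}<\infty,\qquad q(s,t)<-2\ \text{ if }m_{st}=\infty .
\]
Then the reflection representation is faithful, discrete and $\HH^{k,l}$-convex cocompact. In particular, the boundary of $W$ embeds equivariantly in the space of null lines, and its image lifts continuously to a set of null rays with $q(\xi,\xi')<0$ for all distinct $\xi$ and $\xi'$.
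\end{theorem}

The form \eqref{eq:gram} satisfies these hypotheses. Let $\Sigma\subset\Sph^2\times\Sph^2$ be the resulting set of null rays. It is a topological $2$-sphere, and every element of $W$ maps it to $\Sigma$ or to $-\Sigma$.

\begin{lemma}\label{lem:admissible}
$\Sigma$ is an admissible sphere.
\end{lemma}

\begin{proof}
Distinct points $(\xi_+,\xi_-)$ and $(\xi_+',\xi_-')$ of $\Sigma$ satisfy $\xi_+\cdot\xi'_+<\xi_-\cdot\xi_-'$. So the first projection $\Sigma\to\Sph^2$ is injective. By invariance of domain it is a homeomorphism. The same inequality shows that $\Sigma$ is the graph of a map $f$ that strictly decreases distances. In particular $f(-x)\ne-f(x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:examples}]
The action on $\Lambda^2$ defines an isogeny $\SL_4\to\SO(q)$ over $\Q$. Such a map takes arithmetic groups to arithmetic groups \cite[Theorem~4.1]{PR}. So the image of $\SL(4,\Z)$ is commensurable with $\textup{O}(V,q)$. The level $3$ congruence subgroup of $\SL(4,\Z)$ is torsion-free and maps injectively. It therefore contains a subgroup $\Gamma_0$ that maps isomorphically onto a finite-index subgroup of $\rho_m(W)$ preserving $\Sigma$.

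The group $\Gamma_0$ is the fundamental group of a closed hyperbolic $3$-manifold, so it has cohomological dimension $3$. By Lemma~\ref{lem:admissible} and Theorem~\ref{mthm:compact}, it preserves a complete maximal submanifold $B_m$ with boundary $\Sigma$, and
\[
M_m=(B_m\times\R^4)/(\Gamma_0\ltimes\Z^4)
\]
is a compact ERP manifold. It is a flat $\T^4$-bundle over the closed aspherical $3$-manifold $B_m/\Gamma_0$. By geometrisation, this base admits a hyperbolic metric.

By Lemma~\ref{lem:dense}, $\Gamma_0$ is Zariski dense in $\SL(4,\R)$. The Lie algebra of $G_{B_m}$ is normalised by $\Gamma_0$, so it is an ideal in the simple Lie algebra $\mathfrak{sl}(4,\R)$. Its dimension is at most $\dim B_m+\dim\SO(4)=9$, so it is zero. Thus $G_{B_m}$ is discrete. By Theorem~\ref{mthm:complete}, the identity component of the automorphism group of the universal cover is $\R^4$.

It remains to show that infinitely many universal covers occur. If not, then by Theorem~\ref{mthm:complete} we can conjugate so that $B_m=B$ is the same for infinitely many $m$. Let $\widehat G$ be the stabiliser of $B\cup(-B)$ in $\textup{O}(3,3)$. It contains the image of the discrete group $G_B$ with finite index. So it is finitely generated, and each of these groups $\rho_m(W)$ is a subgroup of finite index in it.

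The index does not depend on $m$. Indeed, if $K$ has finite index in two of these subgroups, then by Mostow rigidity its index in either one is the ratio of the hyperbolic covolumes of $K$ and $W$. A finitely generated group has only finitely many subgroups of a given index, and $W$ has finite outer automorphism group. So the representations $\rho_m$ in question fall into finitely many conjugacy classes. This is impossible, because $\operatorname{tr}(r_cr_{c'})=m^2+2$.
\end{proof}

\section{Comparisons with Ricci solitons}\label{s:Ricci}

Under Ricci flow the scalar curvature satisfies $\partial_t\Scal=\Delta\Scal+2\abs{\Ric}^2$. A steady Ricci soliton with constant scalar curvature is therefore Ricci-flat. So none of the solitons in this paper has a counterpart in Ricci flow.

In Laplacian flow the terms quadratic in the torsion change the picture. On an ERP manifold they cancel the effect of the negative Ricci curvature on $\cP$, and they expand the Ricci-flat directions $\cQ$ at a constant rate. On a compact ERP manifold, Theorem~\ref{mthm:compact} and Proposition~\ref{prop:semiflat} show exactly what this means. The $3$-dimensional base stays fixed, the torus fibres grow like $e^{t/2}$ in every direction, and the total volume grows like $e^{2t}$. As $t\to-\infty$ the manifold collapses with bounded curvature to $B/\Gamma_0$. For the examples of Theorem~\ref{mthm:examples}, this limit is a hyperbolic $3$-manifold equipped with a metric determined by the integral monodromy.

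\end{document}
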